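\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\sn}{\mathbb S^n}
\newcommand{\hm}{\mathcal H^n}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\oV}{\overline{\operatorname V}_{n+1}}
\newcommand{\oZ}{\operatorname Z}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\Hess}{\operatorname D^2}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\,\mathrm d}

\title{Wulff-type Inequalities with Optimal Stability\\ for Functions and Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
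\maketitle

\begin{abstract}
We prove a stability version of the Wulff-type inequality of Mussnig and
Ulivelli and extend it from convex functions to functions of bounded
variation on $\R^n$. The deficit controls the squared $L^1$ distance from
the extremals with a constant of the optimal order $n^2$. The underlying
geometric result is that the constant in the quantitative Wulff inequality
in $\R^N$ is of order $N^2$ for all sets of finite perimeter. For convex
bodies, the best constant is $2N^2+O(N)$. We combine the recently proved
centered logarithmic Minkowski inequality and the
Kannan--Lov\'asz--Simonovits theorem with a new convexity criterion for
generalized Cheeger sets.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Geometric Inequalities}
Throughout, $n\ge1$ and $N=n+1$. Let $K\subset\R^N$ be a \textit{convex
body}, by which we mean a compact convex set with non-empty interior, and
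let $h_K$ be its support function. If $E\subset\R^N$ has finite perimeter
and volume $0<|E|<\infty$, then its \textit{anisotropic perimeter} is
\[
P_K(E)=\int_{\partial^*E}h_K(\nu_E)\d\hm,
\]
where $\partial^*E$ is the reduced boundary and $\nu_E$ is the outer unit
normal. \textit{Wulff's inequality} says that the \textit{deficit}
\[
\delta(E,K)=\frac{P_K(E)}{N|K|^{1/N}|E|^{n/N}}-1
\]
is non-negative and vanishes only for homothetic copies of $K$. The distance
from these copies is measured by the \textit{Fraenkel asymmetry}
\[
\alpha(E,K)=\inf\left\{\frac{|E\,\triangle\,(x+rK)|}{|E|}:
x\in\R^N,\ r^N|K|=|E|\right\}.
\]
Figalli, Maggi, and Pratelli \cite{FMP} proved that
\begin{equation}\label{eq:fmp}
\alpha(E,K)^2\le C(N)\,\delta(E,K)
\end{equation}
with $C(N)$ of order $N^{17}$. For convex $E$, the order was lowered to
$N^7$ by Segal \cite{Segal}, to $N^6$ by Harutyunyan \cite{Har}, and to
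$N^{11/2}$ by Kolesnikov and Milman \cite{KM}. The last bound becomes $N^5$
with the Kannan--Lov\'asz--Simonovits (KLS) theorem. Boxes show that the
order is at least $N^2$, and it was conjectured in \cite{Har} that this is
the true order, both in \eqref{eq:fmp} and in the corresponding form of the
Brunn--Minkowski inequality.

\subsection{Wulff-type Inequalities}
Mussnig and Ulivelli \cite{MU} gave an analog of Wulff's inequality for
convex functions. As in their work, let $\varphi\in C(\R^n)$ have a
continuous recession function
$\rho_\varphi(y)=\lim_{t\to\infty}\varphi(ty)/t$, and assume that
\begin{equation}\label{eq:phi}
|\varphi-\rho_\varphi|\text{ is bounded}\qquad\text{and}\qquad
\inf\nolimits_{y\in\R^n}\frac{\varphi(y)}{\sqrt{1+|y|^2}}>0.
\end{equation}
We call $u\in BV(\R^n)$ \textit{admissible} if $u\le0$ and $\{u<0\}$ has
positive and finite measure. Writing $Du=\nabla u\d x+D^su$, we set
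$\oV(u)=\int_{\R^n}|u|\d x$ and
\[
\oZ_\varphi(u)=\int_{\{u<0\}}\varphi(\nabla u)\d x
+\int_{\R^n}\rho_\varphi\Big(\frac{\mathrm dD^su}{\mathrm d|D^su|}\Big)\d|D^su|.
\]
The functions in \cite{MU} are convex and non-positive on a compact convex
domain. We extend them by $0$ instead of $+\infty$ and call the resulting
admissible functions \textit{convex}. For these, $\oV$ and $\oZ_\varphi$ are
the functionals of \cite{MU}. Let $u_\varphi=\min\{\varphi^*,0\}$, where
$\varphi^*$ is the convex conjugate, and put
\begin{align*}
\delta_\varphi(u)&=\frac{\oZ_\varphi(u)}{\oZ_\varphi(u_\varphi)}
\left(\frac{\oV(u_\varphi)}{\oV(u)}\right)^{\frac n{n+1}}-1,\\
\alpha_\varphi(u)&=\inf_{x_o\in\R^n}\frac1{\oV(u)}\int_{\R^n}
\Big|u(x)-r\,u_\varphi\Big(\frac{x-x_o}r\Big)\Big|\d x,
\qquad r^{n+1}=\frac{\oV(u)}{\oV(u_\varphi)}.
\end{align*}
In this notation, \cite[Theorem 1.1]{MU} states that
$\delta_\varphi(u)\ge0$ for convex $u$, with equality exactly when
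$\alpha_\varphi(u)=0$. We remove the convexity assumption and add a
remainder term of optimal size.

\begin{theorem}\label{thm:fct}
There is a universal constant $C$ such that
\[
\alpha_\varphi(u)^2\le C(n+1)^2\,\delta_\varphi(u)
\]
for every $n\ge1$, every $\varphi$ as in \eqref{eq:phi}, and every
admissible $u$. If $u$ is convex, then one can take $C=2e^{16/(n+1)}$. Even
for convex $u$, the factor $C(n+1)^2$ cannot be replaced by a number smaller
than $2n(n+2)$.
\end{theorem}

\subsection{Optimal Stability for Sets}
Theorem~\ref{thm:fct} follows from two results on \eqref{eq:fmp}. The first
one settles the order of $C(N)$ in full generality.

\begin{theorem}\label{thm:sets}
There is a universal constant $C$ such that
\[
\alpha(E,K)^2\le CN^2\,\delta(E,K)
\]
for every $N\ge2$, every convex body $K\subset\R^N$, and every set
$E\subset\R^N$ of finite perimeter with $0<|E|<\infty$.
\end{theorem}

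For convex bodies we also find the leading coefficient.

\begin{theorem}\label{thm:convex}
If $K,L\subset\R^N$ are convex bodies and $\delta=\delta(L,K)$, then
\[
\alpha(L,K)^2\le 2N^2\exp\big(8\min\{\sqrt{2\delta},2/N\}\big)\,\delta .
\]
The best constant in \eqref{eq:fmp} for convex $E$ lies between $2(N^2-1)$
and $2N^2e^{16/N}$.
\end{theorem}

\begin{corollary}\label{cor:bm}
If $K,L\subset\R^N$ are convex bodies and
$t=|K|^{1/N}/(|K|^{1/N}+|L|^{1/N})$, then
\[
|K+L|^{\frac1N}\ge\big(|K|^{\frac1N}+|L|^{\frac1N}\big)
\left(1+\frac{t(1-t)}{2N^2e^{16/N}}\,\alpha(L,K)^2\right).
\]
\end{corollary}

We do not compute the constant in Theorem~\ref{thm:sets}, and we leave open
whether \eqref{eq:fmp} holds with exactly $C(N)=2N^2$.

\subsection{Generalized Cheeger Sets}
We use two theorems from recent preprints, stated in
Section~\ref{se:recent}. The first is the logarithmic Minkowski inequality
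for centered bodies of Liu, Sun, and Xiong \cite{LSX}, which extends the
symmetric case from \cite{OAI}. The idea of deducing stability from
inequalities of this kind is due to Kolesnikov and Milman
\cite[Section 12]{KM}, and with it the order $N^2$ for convex bodies is a
short step from \cite{LSX}. The second is the KLS theorem \cite{BKL,SZ,BK},
which we need only for non-convex sets.

Most of our work goes into passing from arbitrary sets to convex bodies
without losing a power of $N$. We replace $E$ by minimizers of
$P_K(F)/|F|^q$, with $q$ slightly larger than $n/N$, in the spirit of the
selection principle of Cicalese and Leonardi \cite{CL}. The key is
Proposition~\ref{prop:convexity}, a dimension-free criterion for the
convexity of such a minimizer inside a convex container. This is related to
the problem of Stredulinsky and Ziemer \cite{StZ} on isoperimetric regions
in convex sets; for the classical exponent $q=1$, see \cite{ACC}. We take
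the two-point function in the proof from De Philippis and Goldman \cite{DG},
who used it to prove connectedness. The estimates on the convex hull follow
ideas of Almgren \cite{Alm} (see also \cite{KrM}) and of Alvarez, Lasry, and
Lions \cite{ALL}. The new ingredient is the barrier of
Lemma~\ref{le:barrier}.

\section{Preliminaries}
The letters $C$ and $c$ denote positive universal constants that may change
from line to line. Our references for convex bodies and for sets of finite
perimeter are \cite{Schneider} and \cite{Maggi}.

\subsection{Convex Bodies and Sets of Finite Perimeter}
Let $S_E$ be the image of $\hm|_{\partial^*E}$ under $\nu_E$. This measure
on $\sn$ is \textit{centered}, that is, $\int\nu\d S_E=o$, and
$P_K(E)=\int h_K\d S_E$. Hence $P_K(E)$ is monotone, Minkowski linear, and
translation invariant in $K$. For a convex body $M$, the measure $S_M$ is
the surface area measure, and $P_M(M)=N|M|$. We abbreviate
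$d(E,K)=\log(1+\delta(E,K))$.

The asymmetry is symmetric, is invariant under homotheties of either
argument, and satisfies the triangle inequality. If $M$ is a convex body,
then
\begin{equation}\label{eq:alpha}
\alpha(E,M)\le2|E\,\triangle\,M|/|E|,
\end{equation}
because $M$ has a homothetic copy of volume $|E|$ that contains $M$ or is
contained in it.

Write $W(\eta)=\{x:\langle x,\nu\rangle\le\eta(\nu)\text{ for all
}\nu\in\sn\}$ for the Wulff shape of $\eta$. By Aleksandrov's lemma
\cite[Lemma 7.5.3]{Schneider},
\begin{equation}\label{eq:aleks}
|W(h_M+t\xi)|=|M|+t\int\xi\d S_M+o(t)\qquad\text{as }t\to0^+
\end{equation}
for every $\xi\in C(\sn)$.

\subsection{Relative Curvature}
We call a convex body \textit{smooth} if its boundary is of class $C^\infty$
with positive curvature. Fix a smooth body $K$ and let $A(\nu)$ be the
restriction of $\Hess h_K(\nu)$ to $\nu^\perp$. For a convex body $M$ and
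almost every $\nu\in\sn$, Aleksandrov's theorem allows us to define
\[
R_M(\nu)=A(\nu)^{-1/2}\,\Hess h_M(\nu)|_{\nu^\perp}\,A(\nu)^{-1/2}.
\]
The absolutely continuous part of $S_M$ has density $\det R_M$ with respect
to $S_K$. Applied to $M+tK$, this shows that the corresponding density for
the mixed area measure $nS(M[n-1],K,\cdot)$ is the trace of the cofactor
matrix of $R_M$.

For a positive definite $n\times n$ matrix $R$ put
\[
H(R)=\tr R^{-1},\qquad
\widehat H(R)=\tr R^{-1}-\lambda_{\min}(R^{-1})=\max\nolimits_\Pi\tr(\Pi R^{-1}),
\]
where $\Pi$ runs through the orthogonal projections of rank $n-1$. Both
functions are convex and non-increasing in $R$. We write $M\in\cC(a)$ if
$R_M>0$ and $H(R_M)\le na$ almost everywhere. In this case $aM\in\cC(1)$.

\begin{lemma}\label{le:moll}
If $R_M>0$ almost everywhere, then there are smooth bodies $M_k\to M$ with
the following property. If $G\in\{H,\widehat H\}$ and $G(R_M)\le b$ almost
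everywhere in an open set $\omega\subseteq\sn$, then $G(R_{M_k})\le b+o(1)$
uniformly on compact subsets of $\omega$.
\end{lemma}
\begin{proof}
Let $h_{M_k}=\int h_{\vartheta M}\d\mu_k(\vartheta)$, where the $\mu_k$ are
smooth probability measures on $\mathrm{SO}(N)$ whose supports shrink to the
identity. Fatou's lemma for second differences gives
$R_{M_k}\ge\int R_{\vartheta M}\d\mu_k$. Since
$\Hess h_K\le(1+o(1))\Hess h_{\vartheta K}$ uniformly as $\vartheta$ tends
to the identity, we have
$G(R_{\vartheta M}(\nu))\le(1+o(1))\,G(R_M(\vartheta^{-1}\nu))$. Now apply
Jensen's inequality.
\end{proof}

On a smooth hypersurface with normal $\nu$ and second fundamental form
$\II$, we put $B=A^{1/2}\,\II\,A^{1/2}$. The \textit{anisotropic mean
curvature} is $\tr B$. On the boundary of a smooth body $M$ we have
$B=R_M^{-1}$.

\subsection{Two Recent Theorems}\label{se:recent}
\begin{theorem}[\cite{LSX}]\label{thm:lsx}
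If the convex bodies $K,M\subset\R^N$ have their centroids at the origin,
then
\[
\int_{\sn}h_M\log\frac{h_K}{h_M}\d S_M\ge|M|\log\frac{|K|}{|M|}.
\]
\end{theorem}

\begin{theorem}[\cite{BKL,SZ,BK}]\label{thm:kls}
If the uniform probability measure on a convex body $L\subset\R^N$ has
covariance matrix $\Gamma$ and $F\subseteq L$ has finite perimeter, then
\[
\min\{|F|,|L\setminus F|\}\le
C\int_{\partial^*F\cap\interior L}\langle\Gamma\nu_F,\nu_F\rangle^{1/2}\d\hm.
\]
\end{theorem}
This is the affine invariant form of the isoperimetric statement in
\cite[Section 1]{BKL}. If $L$ has its centroid at the origin, then
$-L\subseteq NL$, and
$\langle\Gamma\nu,\nu\rangle^{1/2}\le h_L(\nu)$ by \cite[Theorem 4.1]{KLS}.

\section{Convex Bodies of Bounded Mean Curvature}
\subsection{Mixed Volume Estimates}
In this subsection and the next, $K$ is smooth.

\begin{lemma}\label{le:mixed}
Let $M\in\cC(a)$ and $0\le t\le1$.
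\begin{enumerate}
\item[(i)] We have $S_{(1-t)M+tK}\le(1-t+ta)^nS_M$. In particular,
$S_K\le a^nS_M$.
\item[(ii)] If $a=|K|=1$ and $\delta=\delta(M,K)$, then $|M|\ge1$,
$P_K(M)\le N|M|$, and
\begin{equation}\label{eq:reverse}
t(1-t)\frac nN\big(P_M(K)-N\big)\le
(1+\delta)\big((1-t)(1+\delta)+t|M|^{1/N}\big)^n-1.
\end{equation}
In particular, $0\le P_M(K)-N\le8(|M|-1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{le:moll} and rescaling we may assume that $M$ is smooth. We
also assume $o\in K\cap M$ and write $R=R_M$. Part (i) follows from
$\det((1-t)I+tR^{-1})\le(1-t+ta)^n$.

For (ii), the symmetry of mixed volumes gives
$P_K(M)=\frac1n\int h_MH(R)\d S_M\le N|M|$. Thus $1+\delta\le|M|^{1/N}$, and
the last assertion follows from Wulff's inequality and \eqref{eq:reverse}
with $t=1/2$.

To prove \eqref{eq:reverse}, let $1+y_i$ be the eigenvalues of $R$ and put
$k_i=y_i/(1+y_i)$. Then $b=\sum k_i=n-H(R)\ge0$ and $y_ik_i=y_i-k_i$. The
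numbers $x_i=(1+ty_i)e^{-tk_i}$ are at least $1$, because
$\log(1+ty_i)\ge ty_i/(1+ty_i)\ge tk_i$. Moreover,
\[
x_i-1\ge(1+ty_i)(1-tk_i)-1=t(1-t)(y_i-k_i).
\]
Therefore
\[
\prod(1+ty_i)=e^{tb}\prod x_i\ge1+tb+\sum(x_i-1)\ge1+t(1-t)\sum y_i .
\]
Let $K_t=(1-t)K+tM$ and integrate against the probability measure
$h_KS_K/N$. Since $P_M(K)=\frac1n\int h_K\tr R\d S_K$, we find that the left
side of \eqref{eq:reverse} is at most $P_K(K_t)/N-1$.

The function $g(t)=|K_t|^{1/N}$ is concave, and $P_K(K_t)/N=g^n(g-tg')$. The
function $g-tg'$ is non-decreasing and equals $1+\delta$ at $t=1$. Also
$g(t)\le g(1)-(1-t)g'(1)=(1-t)(1+\delta)+t|M|^{1/N}$. This proves
\eqref{eq:reverse}.
\end{proof}

\subsection{Generalized Cheeger Sets}
Let $q=(n+\lambda)/N$ with $\lambda>0$. A \textit{$q$-Cheeger set} of a
bounded set $\Omega$ is a minimizer of $P_K(F)/|F|^q$ among the subsets
$F\subseteq\Omega$ of positive volume. Equivalently, it minimizes
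\begin{equation}\label{eq:cheeger}
d(F,K)-\frac\lambda N\log|F|.
\end{equation}
Since $d\ge0$, volumes are bounded from below along minimizing sequences.
Hence minimizers exist whenever $\Omega$ has finite perimeter and positive
volume.

The \textit{hull} of $F$ is the convex hull $L$ of the support of the
Lebesgue measure restricted to $F$. We split $S_F=S_F^c+S_F^i$ into the
contributions of $\partial^*F\cap\partial L$ and of
$\Sigma=\partial^*F\cap\interior L$. On the first set we have
$h_L(\nu_F)=\langle x,\nu_F\rangle$, so the divergence theorem gives
\begin{equation}\label{eq:D}
P_L(F)-N|F|=\int_\Sigma\big(h_L(\nu_F)-\langle x,\nu_F\rangle\big)\d\hm.
\end{equation}

\begin{lemma}\label{le:hull}
Let $F$ be bounded with hull $L$, and let $\Lambda=qP_K(F)/|F|$.
\begin{enumerate}
\item[(i)] If $F$ minimizes \eqref{eq:cheeger} among the sets $F\cap U$ with
$U$ closed and convex, then $L\in\cC(\Lambda/n)$.
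\item[(ii)] If $F$ is a $q$-Cheeger set, then in addition
$S_F^c\ge(n/\Lambda)^nS_K$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $h_L$ be twice differentiable at $\nu$, let $y=\nabla h_L(\nu)$, and
let $\eps>0$. For $\xi\in\nu^\perp$ put
$k(\xi)=\frac12\langle(\Hess h_L(\nu)+\eps A(\nu))\xi,\xi\rangle+\beta|\xi|^4$.
If $\beta$ is large, then
$k(\xi)>h_L(\nu+\xi)-\langle y,\nu+\xi\rangle$ for all $\xi\ne o$. Hence the
convex set
\[
U=\{y+x'+t\nu:x'\in\nu^\perp,\ t\le-k^*(x')\}
\]
contains $L$, and its smooth boundary meets $L$ only at $y$. The anisotropic
mean curvature of $\partial U$ at $y$ is $H(R_L(\nu)+\eps I)$.

Extend $z=\nabla h_K(\nu_U)$ from $\partial U$ to a field that is constant
in direction $\nu$. Then $z\in K$, and $\operatorname{div}z$ is the
anisotropic mean curvature of the translates $U_\tau=U-\tau\nu$. For almost
every small $\tau>0$, the divergence theorem and minimality give
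\[
\int_{F\setminus U_\tau}\operatorname{div}z\d x\le P_K(F)-P_K(F\cap U_\tau)
\le(\Lambda+o(1))\,|F\setminus U_\tau|.
\]
The sets $F\setminus U_\tau$ have positive volume and shrink to $y$. Thus
$H(R_L(\nu)+\eps I)\le\Lambda$, and we let $\eps\to0$.

(ii) By (i) and Lemma~\ref{le:mixed}, we have $S_K\le(\Lambda/n)^nS_L$. The
measure $S_K$ is concentrated on the directions at which $h_L$ is
differentiable, and the corresponding boundary points of $L$ are exposed. It
therefore suffices to show that $\hm$-almost every exposed point of $L$ lies
in $\partial^*F$. Such a point belongs to the support of $F$. The usual
comparison of $F$ with $F$ minus a small ball shows that $F$ has positive
lower density there, and the upper density is at most $1/2$. The claim
follows from Federer's theorem \cite[Theorem 16.2]{Maggi}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:convex} and Corollary~\ref{cor:bm}}
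\label{se:proof_convex}
By continuity we may assume that $K$ is smooth. Normalize $|K|=|L|=1$ and
let $d=d(L,K)$ and $\theta=\sqrt{2d}\le\sqrt{2\delta}$. Since $\alpha\le2$
and the case $d=0$ is clear, we may assume that $0<\theta\le2/N$. We will
show that $\alpha(L,K)\le N\theta e^{4\theta}$.

Let $M_0$ minimize \eqref{eq:cheeger} with $\lambda=2\theta$ among the
convex bodies in $L$. Put $\ell=-\log|M_0|$, $d_0=d(M_0,K)$, and
$\theta_0=\sqrt{2d_0}$. Comparison with $L$ gives
$\theta_0^2\le\theta^2-4\theta\ell/N$, and therefore
\begin{equation}\label{eq:absorb}
N\theta_0+2\ell\le N\theta.
\end{equation}
Let $M$ be a homothetic copy of $M_0$ of volume $1$, and place the centroids
of $M$ and $K$ at the origin. By Lemma~\ref{le:hull}, we have $M\in\cC(a)$
with $a=(1+\lambda/n)e^{d_0}$.

Consider the probability measure $\mu=h_MS_M/N$ and the function
$r=h_K/h_M$. We have $\int r\d\mu=e^{d_0}$, and $\int\log r\d\mu\ge0$ by
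Theorem~\ref{thm:lsx}. Thus the relative entropy of $\mu$ with respect to
$e^{-d_0}r\mu$ is at most $d_0$. Pinsker's inequality yields
$\int(e^{-d_0}r-1)_+\d\mu\le\theta_0/2$, whence
\[
\int(r-1)_+\d\mu\le e^{d_0}\Big(\frac{\theta_0}2+d_0\Big)
\le\frac{\theta_0}2\,e^{d+\theta}.
\]
Let $M_t=(1-t)M+tK$ and $\xi=(h_K-h_M)_+$. Since
$M_{t+\tau}\cup M_t\subseteq W(h_{M_t}+\tau\xi)$, formula \eqref{eq:aleks}
bounds the derivative of the Lipschitz function $t\mapsto|M_t\setminus M|$
by $\int\xi\d S_{M_t}$. By Lemma~\ref{le:mixed}(i), this is at most
$a^n\int\xi\d S_M$. Using $Nd\le\theta$, we obtain
\[
\alpha(M,K)\le2|K\setminus M|\le2a^nN\int(r-1)_+\d\mu
\le N\theta_0e^{\lambda+Nd+\theta}\le N\theta_0e^{4\theta}.
\]
By \eqref{eq:alpha}, we have $\alpha(L,M)\le2\ell$. The triangle inequality
and \eqref{eq:absorb} now give the desired estimate.

For the lower bound on the constant, let $K=[-1,1]^N$ and
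$k=\lfloor N/2\rfloor$. Let $L=\prod[-a_i,a_i]$, where $a_i=e^{\tau(N-k)}$
for $i\le k$ and $a_i=e^{-\tau k}$ for $i>k$. Then
\[
\alpha(L,K)=2\big(1-e^{-\tau k(N-k)}\big),\qquad
\delta(L,K)=\frac1N\sum\frac1{a_i}-1=\frac{k(N-k)}2\tau^2+O(\tau^3).
\]
As $\tau\to0^+$, the quotient $\alpha^2/\delta$ tends to
$8k(N-k)\ge2(N^2-1)$.

The corollary follows by the argument of \cite{FMP}. Let $M=K+L$,
$\delta_1=\delta(M,K)$, and $\delta_2=\delta(M,L)$. From
$N|M|=P_K(M)+P_L(M)$ we get
\[
|M|^{1/N}=(|K|^{1/N}+|L|^{1/N})(1+t\delta_1+(1-t)\delta_2).
\]
It remains to note that
$\alpha(L,K)^2\le2N^2e^{16/N}(\sqrt{\delta_1}+\sqrt{\delta_2})^2$ and
$t(1-t)(\sqrt{\delta_1}+\sqrt{\delta_2})^2\le t\delta_1+(1-t)\delta_2$.\qed

\section{Convexity of Generalized Cheeger Sets}
Throughout this section, $K$ is smooth. Our goal is the following criterion.

\begin{proposition}\label{prop:convexity}
There is a universal constant $c_0>0$ with the following property. Let
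$n/N<q\le1$, let $F$ be a $q$-Cheeger set of a convex body $\Omega$, and let
$\Lambda=qP_K(F)/|F|$. If
\begin{equation}\label{eq:criterion}
(\Lambda/n)^N\,P_\Omega(F)\le(N+c_0)\,|K|,
\end{equation}
then $F$ coincides with its hull up to a null set.
\end{proposition}

\subsection{Construction of a Barrier}
We begin with an Euler--Lagrange inequality.

\begin{lemma}\label{le:EL}
Let $\sigma$ be a finite non-negative measure on $\sn$ whose absolutely
continuous part has an almost everywhere positive density $\sigma'$ with
respect to $S_K$, and let $\phi\in C^1((0,\infty))$. If $M$ minimizes
\[
M'\mapsto P_K(M')+\int h_{M'}\d\sigma-\phi(|M'|)
\]
among the convex bodies $M'\subseteq M$, then, almost everywhere, $R_M>0$
and
\[
H(R_M)+\sigma'\det R_M^{-1}\le\phi'(|M|).
\]
\end{lemma}
\begin{proof}
Let $\xi\ge0$ be continuous and $M_t=W(h_M-t\xi)$. Then
$h_M-h_{M_t}\ge t\xi$, and therefore
\begin{align*}
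P_K(M)-P_K(M_t)&=\sum_{j=0}^{n-1}\int(h_M-h_{M_t})\d S(M[j],M_t[n-1-j],K,\cdot)\\
&\ge nt\int\xi\d S(M[n-1],K,\cdot)+o(t).
\end{align*}
Minimality and \eqref{eq:aleks} give
$nS(M[n-1],K,\cdot)+\sigma\le\phi'(|M|)S_M$. The statement follows by
comparing the densities of the absolutely continuous parts.
\end{proof}

\begin{lemma}\label{le:barrier}
There are universal constants $\eps,\zeta>0$ with the following property.
Let $|K|=1$ and let $L\in\cC(1)$ satisfy $|L|\le1+\zeta$. Let $\sigma$ be a
centered non-negative measure with $\int h_L\d\sigma\le\zeta$, and let
$\omega\subseteq\sn$ be an open set on which $\sigma\ge S_K$. Then there is
a convex body $M\subset\interior L$ with $R_M>0$ almost everywhere such that
\[
\widehat H(R_M)\le n-\frac\eps2\quad\text{a.e.\ in }\sn,\qquad
H(R_M)\le n-\frac\eps2\quad\text{a.e.\ in }\omega.
\]
\end{lemma}
\begin{proof}
Let $\zeta=\eps^4$ with $\eps$ small; the constants $C$ below do not depend
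on $\eps$. By Lemma~\ref{le:mixed}, we have $|L|\ge1$, $P_K(L)\le N|L|$, and
$N\le P_L(K)\le N+8\zeta$. We add $\zeta S_K/N$ to $\sigma$, so that
$\sigma'>0$ and $\int h_L\d\sigma\le3\zeta$. For a convex body
$M\subseteq L$ write $s=1-|M|\ge-\zeta$ and $\delta=\delta(M,K)$, and define
\[
\cF(M)=\big(P_K(M)-n|M|-1\big)-\eps\big(P_M(K)-N+s\big)+2s^2+\int h_M\d\sigma.
\]

\textit{Step 1: a priori bounds.} We have $\cF(L)\le C\zeta$. As $\sigma$ is
centered, $\int h_M\d\sigma\ge0$. Moreover, $v^{-1/N}\ge1+(1-v)/N$ implies
$Nv^{n/N}-nv-1\ge-(1-v)^2$ for $v>0$. Consequently, if $\cF(M)\le\cF(L)$,
then
\begin{equation}\label{eq:coercive}
N\delta|M|^{n/N}+s^2\le\eps\big(P_M(K)-N+s\big)+C\zeta.
\end{equation}
Since $P_M(K)\le P_L(K)\le N+8\zeta$, this gives
\begin{equation}\label{eq:apriori}
s\le2\eps\qquad\text{and}\qquad N\delta\le C\eps^2.
\end{equation}

\textit{Step 2: the Euler--Lagrange inequality.} Let $M$ minimize $\cF$
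among the convex bodies in $L$ with $S_K\le eS_M$. This condition is closed
and is satisfied by $L$, so $M$ exists by \eqref{eq:apriori} and the
Blaschke selection theorem. For convex bodies $M'\subseteq M$ put
\[
\cG(M')=\cF(M')+\eps e\left(|M|\log\frac{|M|}{|M'|}
-\int(h_M-h_{M'})\d S_M\right).
\]
Wulff's inequality for $P_{M'}(M)$ shows that $\cG\ge\cF$, and equality
holds at $M$. The functional $\cG$ has the form considered in
Lemma~\ref{le:EL}, with the non-negative measure $\sigma+\eps(eS_M-S_K)$ and
with
\[
\phi'(v)=n-\eps+4(1-v)+\eps e|M|/v.
\]
By \eqref{eq:apriori}, $\cG$ has a minimizer $M'$, and $\phi'(|M'|)\le n+1$.
Lemmas~\ref{le:EL} and \ref{le:mixed}(i) give $M'\in\cC(1+1/n)$ and
$S_K\le eS_{M'}$. Hence $\cG(M')\ge\cF(M')\ge\cF(M)=\cG(M)$, so $M$ itself
minimizes $\cG$. We apply Lemma~\ref{le:EL} to $M$ and write $T=R_M^{-1}$.
Almost everywhere, we get $\tr T\le n+1$ and
\begin{equation}\label{eq:ELT}
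\tr T+(\sigma'-\eps)\det T\le n-\eps+4s.
\end{equation}

\textit{Step 3: we have $s\le C\eps^2$.} We may assume that $s>0$. Where
$b=\tr T-n$ is non-negative, we have $\det T\le e^b\le1+2b$, and
\eqref{eq:ELT} gives $b\le5s$. Thus $aM\in\cC(1)$ for $a=1+5s/n$. By
Lemma~\ref{le:mixed}, the number $w=\log|aM|$ satisfies
\[
0\le w\le N\log a-s\le10s.
\]
For $0<t\le1/2$, the right side of \eqref{eq:reverse} for the body $aM$ is
at most
\[
\exp\Big(N\delta+\frac nN\,tw(1+w)\Big)-1\le2N\delta+\frac nN\,tw+Ctw^2,
\]
where we used \eqref{eq:apriori}. Therefore
\[
0\le P_{aM}(K)-N\le\frac{8N\delta}t+(1+2t)w+Cw^2.
\]
Since $P_M(K)-N\le P_{aM}(K)-N+N(a^{-1}-1)$ and
$N(a^{-1}-1)\le-N\log a+Cs^2$, it follows that
\[
P_M(K)-N+s\le\frac{8N\delta}t+20ts+Cs^2.
\]
We choose $t=16\eps$ and insert this into \eqref{eq:coercive}. The terms
containing $\delta$ can be dropped because $|M|^{n/N}\ge1/2$. We are left
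with $s^2\le C\eps^2s+C\eps s^2+C\eps^4$, which proves the claim.

\textit{Step 4: conclusion.} For small $\eps$, the right side of
\eqref{eq:ELT} is now at most $n-3\eps/4$. On $\omega$ we have
$\sigma'\ge1$, and so $\tr T\le n-3\eps/4$ there. Almost everywhere in
$\sn$, the product of the $n-1$ largest eigenvalues of $T$ is at most
$e^{\tr T-(n-1)}\le e^2$. Hence $\eps\det T\le\lambda_{\min}(T)$, and
\eqref{eq:ELT} gives $\widehat H(R_M)\le n-3\eps/4$. Finally, we shrink $M$
slightly towards an interior point.
\end{proof}

\subsection{Regularity and Second Variation}
Let $F$ be a $q$-Cheeger set of a convex body $\Omega$, where $q\le1$, and
let $L$ be its hull. Intersection with a convex set does not increase $P_K$.
Hence every bounded set $F'$ of finite perimeter satisfies
\[
P_K(F')\ge P_K(F'\cap\Omega)\ge P_K(F)-\frac{P_K(F)}{|F|}\,|F\,\triangle\,F'|,
\]
so $F$ is an almost minimizer of $P_K$ in the whole space. We use the
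following facts from regularity theory; see \cite{SSA,DPM} and
\cite[Section 2]{DG}. Here $\partial F$ is the closure of $\partial^*F$.
\begin{enumerate}
\item[(R1)] The set $\partial^*F$ is a $C^1$ hypersurface, relatively open
in $\partial F$, and it contains $\partial F\cap\partial L$.
\item[(R2)] The hypersurface $\Sigma=\partial^*F\cap\interior L$ is smooth,
and $\tr B=\Lambda$ on it.
\item[(R3)] The compact set $Z=\partial F\setminus\partial^*F$ is empty if
$N\le3$, and $\mathcal H^{n-2}(Z)=0$ otherwise. Together with the density
estimates, this yields Lipschitz functions $0\le\chi_k\le1$ that vanish near
$Z$ and satisfy $\chi_k\to1$ a.e.\ on $\Sigma$ and
$\int_\Sigma|\nabla\chi_k|^2\to0$.
\end{enumerate}
The last assertion of (R1) does not require $K$ to be symmetric. Indeed, a
blow-up $G$ of $F$ at a point of $\partial F\cap\partial L$ minimizes $P_K$
locally and lies in a half-space $\mathbb H$ with
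$o\in\partial G\cap\partial\mathbb H$. Hopf's barrier argument gives
$\partial\mathbb H\subseteq\partial G$. Then $\mathbb H\setminus G$
minimizes $P_{-K}$ locally and has no perimeter on $\partial\mathbb H$, so
by the same argument its boundary does not meet $\partial\mathbb H$. Hence
$\mathbb H$ is a blow-up of $F$, and the $\eps$-regularity theorem applies.

The Jacobi operator on $\Sigma$ and its quadratic form are
\[
Jf=\operatorname{div}_\Sigma(A\nabla f)+\tr(A\,\II^2)f,\qquad
Q(\psi)=\int_\Sigma\langle A\nabla\psi,\nabla\psi\rangle-\tr(A\,\II^2)\psi^2 .
\]
The form $Q$ is the second variation of $P_K-\Lambda|\cdot|$.
Differentiating $P_K(F_t)\ge P_K(F)(|F_t|/|F|)^q$ twice along a normal
variation, we obtain
\begin{equation}\label{eq:stable}
Q(\psi)\ge-\frac{(1-q)\Lambda}{|F|}\Big(\int_\Sigma\psi\Big)^2
\end{equation}
for Lipschitz functions $\psi$ with compact support in $\Sigma$.

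For a convex body $M$, define the bounded and locally Lipschitz function
\[
f_M(x)=h_M(\nu_F(x))-\langle x,\nu_F(x)\rangle,\qquad x\in\Sigma.
\]
Translations and dilations of $\Sigma$ give $J\nu_F=o$ and
$J\langle x,\nu_F\rangle=\Lambda$. If $M$ is smooth, the chain rule
therefore yields $Jf_M=\tr(R_MB^2)-\Lambda$. For an orthogonal projection
$\Pi$ that commutes with $B$, expanding
$\|R^{1/2}B\Pi-R^{-1/2}\Pi\|^2\ge0$ shows that
\[
\tr(RB^2)\ge\tr(RB^2\Pi)\ge2\tr(B\Pi)-\tr(\Pi R^{-1}).
\]
We take $\Pi=I$, or the projection that removes one eigenvector for the
least eigenvalue of $B$. For smooth $M$, this gives
\begin{equation}\label{eq:Jf}
Jf_M\ge\max\big\{\Lambda-H(R_M),\ \Lambda-2\lambda_{\min}(B)-\widehat H(R_M)\big\}.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:convexity}}
Condition \eqref{eq:criterion} is invariant under dilations of $K$ and under
simultaneous dilations of $F$ and $\Omega$. We may thus assume that $|K|=1$
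and $\Lambda=n$. Then $P_L(F)\le N+c_0$. Wulff's inequality gives
$n\ge qN|F|^{-1/N}$, so $|F|\ge1$. It also gives $N|L|^{1/N}\le P_L(F)$, so
$|L|\le e^{c_0}$. By \eqref{eq:D} and \eqref{eq:stable},
\begin{equation}\label{eq:small}
\int_\Sigma f_L\le c_0\qquad\text{and}\qquad
Q(\psi)\ge-\Big(\int_\Sigma\psi\Big)^2.
\end{equation}
Note that $f_L>0$ on $\Sigma$, and that $f_L(x)\to0$ as $x$ approaches
$\partial L$, by (R1).

By Lemma~\ref{le:hull}, we have $L\in\cC(1)$, and the centered measure
$\sigma=S_F-S_K$ satisfies $\sigma\ge S_F^i$. Furthermore,
$\int h_L\d\sigma=P_L(F)-P_L(K)\le c_0$. Let $\omega$ be the image of
$\{x\in\Sigma:B(x)>0\}$ under $\nu_F$, which is open. Where $B>0$, we have
$\det B\le1$ because $\tr B=n$. The area formula therefore gives
$S_F^i\ge S_K$ on $\omega$. If $c_0$ is small, then Lemma~\ref{le:barrier}
applies and provides a body $M\subset\interior L$.

We claim that, in the weak sense on $\Sigma$,
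\begin{equation}\label{eq:sub}
Jf_L\ge0\qquad\text{and}\qquad Jf_M\ge\eps/4.
\end{equation}
To see this, apply \eqref{eq:Jf} to the approximating bodies from
Lemma~\ref{le:moll}. For $L$, use the first term of the maximum. For $M$,
use the second term where $\lambda_{\min}(B)\le\eps/8$, and the first term
elsewhere. This is possible because, within a compact subset of $\Sigma$,
the points with $\lambda_{\min}(B)\ge\eps/8$ have their normals in a compact
subset of $\omega$. Passing to the limit gives \eqref{eq:sub}.

Let $g$ be bounded and locally Lipschitz on $\Sigma$, negative near
$\partial L$, and such that $Jg\ge\theta$ for a constant $\theta\ge0$. Then
$\chi_kg_+$ has compact support in $\Sigma$. Testing with $\chi_k^2g_+$
gives
\begin{equation}\label{eq:cutoff}
Q(\chi_kg_+)\le-\theta\int_\Sigma\chi_k^2g_+
+\int_\Sigma g_+^2\langle A\nabla\chi_k,\nabla\chi_k\rangle
=-\theta\int_\Sigma g_++o(1).
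\end{equation}
Since $M\subset\interior L$, we may take $g=f_M$. By \eqref{eq:small}, the
number $m=\int_\Sigma(f_M)_+$ satisfies $\eps m/4\le m^2$ and $m\le c_0$.
For $c_0<\eps/4$ this forces $f_M\le0$. The same argument applies to all
small translates of $M$, and so $\sup_\Sigma f_M<0$.

Now test the second inequality in \eqref{eq:sub} with $\psi^2/|f_M|$. This
gives
\[
Q(\psi)\ge\frac\eps4\int_\Sigma\frac{\psi^2}{|f_M|}
\]
for all Lipschitz functions $\psi$ with compact support in $\Sigma$. On the
other hand, \eqref{eq:cutoff} applies to $g=f_L+\tau f_M$ with $\theta=0$,
for every $\tau>0$. The two inequalities together show that $g_+=0$. Letting
$\tau\to0$, we get $f_L\le0$ on $\Sigma$, which is possible only if
$\Sigma=\emptyset$. Thus $F$ has no perimeter in $\interior L$, and $F=L$ up
to a null set.\qed

\section{From Convex Bodies to Sets and Functions}
\subsection{Trimming}
The next lemma provides a container to which
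Proposition~\ref{prop:convexity} can be applied.

\begin{lemma}\label{le:trim}
Let $E$ be a bounded set of finite perimeter and $K$ a convex body, with
$|E|=|K|=1$. Suppose that $\delta(E,K)\le\lambda^2$, where $0<N\lambda\le c$.
Then there are a set $F_1\subseteq E$ and smooth bodies $K_1\subseteq K$ and
$\Omega\supseteq F_1$ such that
\[
|F_1|,|K_1|\ge e^{-2N\lambda},\qquad d(F_1,K_1)\le2\lambda^2,\qquad
P_\Omega(F_1)\le e^{C\lambda}N|F_1|.
\]
\end{lemma}
\begin{proof}
Let $q=(n+\lambda)/N$. For $F\subseteq E$ and convex bodies $K'\subseteq K$
consider
\[
\Phi(F,K')=d(F,K')-\frac\lambda N\log\big(|F||K'|\big)
=\log\frac{P_{K'}(F)}{N|F|^q|K'|^{(1+\lambda)/N}}.
\]
Its infimum is at most $\lambda^2$. Choose a minimizing sequence $(F_k,K_k)$
with $\Phi(F_k,K_k)\le2\lambda^2$, in which $K_k$ is smooth and $F_k$ is a
$q$-Cheeger set of $E$ with respect to $K_k$. Each pair then satisfies the
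asserted bounds on the volumes and on $d$. Let $L_k$ be the hull of $F_k$.
After passing to a subsequence, the volumes $|F_k|$ converge, $K_k\to K_*$,
$L_k\to L_*$, and $S_{F_k}\to S_*$ weakly. The body $K_*$ minimizes
\[
K'\mapsto\log\int h_{K'}\d S_*-\frac{1+\lambda}N\log|K'|
\]
among the convex bodies in $K$. Translate $L_*$ so that it contains the
origin, and compare $K_*$ with $W(h_{K_*}-th_{L_*})$. By \eqref{eq:aleks},
\[
\frac{\int h_{L_*}\d S_*}{\int h_{K_*}\d S_*}
\le(1+\lambda)\frac{P_{L_*}(K_*)}{N|K_*|}.
\]
Hence, for some large $k$, the sets $F=F_k$, $L=L_k$, and $K'=K_k$ satisfy
\begin{equation}\label{eq:joint}
\frac{P_L(F)}{P_{K'}(F)}\le(1+2\lambda)\frac{P_L(K')}{N|K'|}.
\end{equation}
It suffices to show that $P_L(F)\le e^{C\lambda}N|F|$, since we can then
take a smooth body $\Omega\supseteq L$ close to $L$.

This claim and \eqref{eq:joint} are scale invariant, so we normalize
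$|F|=|K'|=1$ and place the centroid of $L$ at the origin. Now
\eqref{eq:joint} gives $P_L(F)\le e^{C\lambda}P_L(K')$. The number
$a=qP_{K'}(F)/n$ satisfies $1\le a^n\le e^{C\lambda}$. By
Lemma~\ref{le:hull}, with $K'$ as the reference body, we have $L\in\cC(a)$
and
\[
\int h_L\d S_F^i\le P_L(F)-a^{-n}P_L(K')\le C\lambda P_L(F).
\]
From \eqref{eq:D} and $-L\subseteq NL$ we obtain
\[
P_L(F)-N\le(N+1)\int h_L\d S_F^i\le CN\lambda P_L(F).
\]
For small $c$, this shows that $P_L(F)\le2N$, and therefore
$\int h_L\d S_F^i\le CN\lambda$. Theorem~\ref{thm:kls} now gives
$\min\{1,|L|-1\}\le CN\lambda$, that is, $|L|\le1+CN\lambda$. Finally,
Lemma~\ref{le:mixed}(ii) for the body $aL$ yields
\[
P_L(K')\le P_{aL}(K')\le N+8(|aL|-1)\le N(1+C\lambda).
\]
Thus $P_L(F)\le e^{C\lambda}N$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sets}}
By intersecting $E$ with suitable large balls, we may assume that $E$ is
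bounded. Normalize $|E|=|K|=1$. Since $\alpha\le2$, it suffices to prove
that $\alpha(E,K)\le CN\lambda$ whenever $\delta(E,K)\le\lambda^2$ and
$0<N\lambda\le c$.

Take $F_1$, $K_1$, and $\Omega$ from Lemma~\ref{le:trim}. The bound on
$P_\Omega(F_1)$ means that
\begin{equation}\label{eq:F1}
d(F_1,\Omega)+\frac1N\log\frac{|\Omega|}{|F_1|}\le C\lambda,
\end{equation}
and both terms on the left are non-negative. Define the smooth body
\[
K_2=|K_1|^{-1/N}K_1+\lambda|\Omega|^{-1/N}\Omega,
\]
and let $F_2$ be a $q$-Cheeger set of $\Omega$ with respect to $K_2$, where
$q=(n+\lambda)/N$. For every set $F$ of finite perimeter,
\begin{equation}\label{eq:K2}
\frac{P_{K_2}(F)}{N|F|^{n/N}}=1+\lambda+\delta(F,K_1)+\lambda\,\delta(F,\Omega).
\end{equation}
Comparing $F_2$ with $F_1$ and using \eqref{eq:F1}, we find
\[
\big(1+\lambda+\delta(F_2,K_1)+\lambda\,\delta(F_2,\Omega)\big)
\left(\frac{|\Omega|}{|F_2|}\right)^{\lambda/N}\le1+\lambda+C\lambda^2.
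\]
Consequently,
\begin{equation}\label{eq:F2}
\delta(F_2,K_1)\le C\lambda^2,\qquad\delta(F_2,\Omega)\le C\lambda,\qquad
|\Omega|\le e^{CN\lambda}|F_2|.
\end{equation}
The Brunn--Minkowski inequality gives $|K_2|^{1/N}\ge1+\lambda$, so that
also $\delta(F_2,K_2)\le C\lambda^2$ by \eqref{eq:K2}. With
$\Lambda=qP_{K_2}(F_2)/|F_2|$, we obtain
\[
\Big(\frac\Lambda n\Big)^N\frac{P_\Omega(F_2)}{|K_2|}
=\Big(1+\frac\lambda n\Big)^N\big(1+\delta(F_2,K_2)\big)^N\,
\frac{P_\Omega(F_2)}{|F_2|}\le Ne^{C\lambda}\le N+c_0,
\]
provided that $c$ is small. By Proposition~\ref{prop:convexity}, the set
$F_2$ is a convex body.

Theorem~\ref{thm:convex} and \eqref{eq:F2} now give
$\alpha(F_2,K_1)\le CN\lambda$. Moreover, $|K\setminus K_1|\le2N\lambda$ and
\[
|E\,\triangle\,F_2|\le|E\setminus F_1|+|\Omega\setminus F_1|
+|\Omega\setminus F_2|\le CN\lambda.
\]
By \eqref{eq:alpha} and the triangle inequality,
$\alpha(E,K)\le CN\lambda$.\qed

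\subsection{Proof of Theorem~\ref{thm:fct}}
Following \cite{MU}, we associate with an admissible function $u$ the set
\[
E_u=\{(x,t)\in\R^n\times\R:|t|<-u(x)\},\qquad|E_u|=2\,\oV(u).
\]
Let $\eta(y,t)=|t|\varphi(y/|t|)$ for $t\ne0$, and let
$\eta(y,0)=\rho_\varphi(y)$. By \eqref{eq:phi}, the function $\eta$ is
continuous and positive on $\sn$. Its Wulff shape
\[
K=W(\eta)=\{(x,t):|t|\le-\varphi^*(x)\}
\]
is the closure of $E_{u_\varphi}$. We have $0\le h_K\le\eta$, and
$h_K=\eta$ holds $S_K$-almost everywhere \cite[Lemma 7.5.1]{Schneider}.
Thus $2\oZ_\varphi(u_\varphi)=\int\eta\d S_K=N|K|$.

The epi-graph $G$ of $u$ has locally finite perimeter, and
\[
\int_{\partial^*G\cap(U\times\R)}h_K(\nu_G)\d\hm
=\int_Uh_K(\nabla u,-1)\d x
+\int_Uh_K\Big(\frac{\mathrm dD^su}{\mathrm d|D^su|},0\Big)\d|D^su|
\]
for Borel sets $U\subseteq\R^n$; see \cite{DalMaso}. Let $U$ be the set
where the approximate lower limit of $u$ is negative. It agrees with
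$\{u<0\}$ almost everywhere, and $U\times\R$ contains
$\partial^*G\cap\{t<0\}$ up to an $\hm$-null set. The set $E_u$ arises from
$G\cap\{t<0\}$ by even reflection, which creates no perimeter on $\{t=0\}$.
Hence $E_u$ has finite perimeter and $P_K(E_u)\le2\oZ_\varphi(u)$. This
shows that
\[
\delta(E_u,K)\le\delta_\varphi(u).
\]
The vertical sections of $E_u$ and $K$ are centered intervals, so a vertical
translation of a dilate of $K$ cannot decrease the volume of its symmetric
difference with $E_u$. Therefore $\alpha(E_u,K)=\alpha_\varphi(u)$. If $u$
is convex, then so is $E_u$. The two inequalities now follow from
Theorems~\ref{thm:sets} and \ref{thm:convex}.

For optimality, take $\varphi(y)=1+\sum_{i=1}^n|y_i|$, so that
$K=[-1,1]^N$. Let $u$ be equal to $-a_N$ on $\prod_{i=1}^n[-a_i,a_i]$ and to
$0$ elsewhere, with the numbers $a_i$ from Section~\ref{se:proof_convex}.
Then $\delta_\varphi(u)=\delta(E_u,K)$, and
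$\alpha_\varphi(u)^2/\delta_\varphi(u)$ tends to a limit that is at least
$2(N^2-1)=2n(n+2)$.\qed

\end{document}
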